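\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SDP}{\mathrm{SDP}}

\begin{document}

\title{The Grothendieck Constant of the Unitary Group Tends to $\pi/2$}
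\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Grothendieck problem over the unitary group asks for the maximum of $\re\sum_{ij}\tr(C_{ij}^*U_iV_j^*)$ over $d\times d$ unitary matrices $U_i,V_j$, with no positivity assumption on $C$. For $d=1$ the integrality gap of its semidefinite relaxation is the complex Grothendieck constant, whose value is unknown. We prove that the gap converges to exactly $\pi/2$ as $d\to\infty$. A simple rounding attains the ratio $2/\pi-o(1)$, and under the Unique Games Conjecture it is NP-hard to do asymptotically better. We also find the exact limit over complex Stiefel manifolds of every aspect ratio. The lower bounds hold over the reals too, and place the gap of the orthogonal group between $\pi/2-o(1)$ and $1.76$ for large $d$.

The main ingredient is that the Fourier sine transform of free probability has norm exactly $2/\pi$ from $L_\infty$ to $L_1$. This is the free analog of a conjecture of K\"onig that is false in the commutative setting. It also proves the conjecture of Wan and Wu that $\pi/2$ is the optimal constant in the Grothendieck inequality for irreducible inclusions of finite factors.
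\end{abstract}

\section{Introduction}

Given a real $n\times n$ matrix $C$, the Grothendieck problem is
\begin{equation}\label{eq:classical}
\max_{x_i,y_j\in\{\pm1\}}\ \sum_{i=1}^n\sum_{j=1}^nC_{ij}x_iy_j .
\end{equation}
Grothendieck~\cite{Gro} showed that replacing the signs by unit vectors increases the maximum by at most a universal factor $K_G^{\RR}$. Alon and Naor~\cite{AN} turned this inequality into an approximation algorithm. Raghavendra and Steurer~\cite{RS} proved that $1/K_G^{\RR}$ is the best ratio achievable in polynomial time, assuming the Unique Games Conjecture. Neither $K_G^{\RR}$ nor its complex counterpart $K_G^{\CC}$ is known; see~\cite{Kri,Haa87,BMMN} and, for recent bounds, \cite{Saha,HJM}. For $C\succeq0$, which is the little Grothendieck problem, the sharp constants are classical.

Bandeira, Kennedy and Singer~\cite{BKS} let the variables range over the orthogonal group $\OOO_d$ or the unitary group $\UUU_d$. They found the exact integrality gap when $C\succeq0$, and raised the bipartite problem as an open direction. That problem is the subject of this paper.

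Let $\KK$ be $\RR$ or $\CC$. For $r\geq d$, let $\SSS(d,r)=\{U\in\KK^{d\times r}:UU^*=I\}$ be the Stiefel manifold, so that $\SSS(d,d)$ is $\OOO_d$ or $\UUU_d$. For an arbitrary $C\in\KK^{dn\times dn}$ with $d\times d$ blocks $C_{ij}$, consider
\begin{equation}\label{eq:problem}
\OPT_r(C)=\max_{U_i,V_j\in\SSS(d,r)}\ \re\sum_{i=1}^n\sum_{j=1}^n\tr\left(C_{ij}^*U_iV_j^*\right)
\end{equation}
and its relaxation
\begin{equation}\label{eq:sdp}
\SDP(C)=\sup_{m\geq d}\ \max_{X_i,Y_j\in\SSS(d,m)}\ \re\sum_{i=1}^n\sum_{j=1}^n\tr\left(C_{ij}^*X_iY_j^*\right).
\end{equation}
The supremum is reached at $m=2dn$, and (\ref{eq:sdp}) is a semidefinite program in the Gram matrix of the rows. Let $K_{\KK}(d,r)$ be the supremum of $\SDP(C)/\OPT_r(C)$ over all $n$ and all $C\neq0$, and put $K_{\KK}(d)=K_{\KK}(d,d)$. Thus $K_{\KK}(1)=K_G^{\KK}$.

The noncommutative Grothendieck inequality~\cite{Haa85,NRV} gives $K_{\CC}(d)\leq2$ and $K_{\RR}(d)\leq2\sqrt2$. The positive semidefinite instances of~\cite{BKS} give $\liminf_d K_{\KK}(d)\geq(3\pi/8)^2\approx1.388$. Our main result determines the limit in the unitary case. Unless stated otherwise, limits are taken as
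\[
d\to\infty,\qquad r=r(d)\geq d,\qquad d/r\to\lambda\in(0,1].
\]

\begin{theorem}\label{thm:main}
We have
\[
\lim_{d\to\infty}K_{\CC}(d)=\frac\pi2 .
\]
More generally, $K_{\CC}(d,r)\to1/\beta(\lambda)$, with $\beta$ as defined below. The output of Algorithm~\ref{alg} has expected value at least $(\beta(\lambda)-o(1))\,\SDP(C)$, uniformly in $n$ and $C$.
\end{theorem}

\begin{definition}\label{def:beta}
For $0<\lambda\leq1$, let $x_\pm(\theta)=1+\lambda\pm2\sqrt\lambda\cos\theta$ and
\[
\beta(\lambda)=\frac2\pi\int_0^\pi\frac{\sin^2\theta}{\sqrt{x_+(\theta)\,x_-(\theta)}}\,d\theta .
\]
In particular $\beta(1)=2/\pi$, and $\beta(\lambda)\to1$ as $\lambda\to0$.
\end{definition}

So in high dimension general instances have a strictly larger gap than positive semidefinite ones, and both gaps are explicit. The lower bound does not depend on the field. The matching rounding does use complex phases, and we have not determined the real limit.

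\begin{theorem}\label{thm:real}
We have $\liminf K_{\RR}(d,r)\geq1/\beta(\lambda)$. For the orthogonal group,
\[
\frac\pi2\leq\liminf_{d\to\infty}K_{\RR}(d)\leq\limsup_{d\to\infty}K_{\RR}(d)<1.76 .
\]
\end{theorem}

The same barrier applies to all efficient algorithms. We state this conditionally on the Unique Games Conjecture~\cite{Khot}, a proof of which was recently announced~\cite{OAI}.

\begin{theorem}\label{thm:hard}
Assume the Unique Games Conjecture, and let $\varepsilon>0$. For every sufficiently large fixed $d$, and for both fields, it is NP-hard to approximate $\OPT_{r}(C)$ within the ratio $\beta(\lambda)+\varepsilon$. In particular, the approximation threshold over $\UUU_d$ tends to $2/\pi$.
\end{theorem}

The hard instances come from the operator that multiplies Hermite polynomials of degree $2k+1$ by $(-1)^k$. The task is to bound its norm from $L_\infty$ to $L_1$ independently of the number of variables. We show that this operator satisfies a quartic identity, up to an error that comes only from Wick diagrams with a crossing. Such diagrams are absent in free probability, and the relevant ones are negligible for large matrices. Applying the identity to a resolvent then gives the sharp bound in a few lines.

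\textbf{Organization of the paper:} Section~\ref{sec:alg} states the algorithm, and Section~\ref{sec:related} compares our results with earlier work. Section~\ref{sec:app} gives two applications. The rounding is analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:sine} contains the quartic identity and the free inequality. The integrality gap is built in Section~\ref{sec:gap} and converted into hardness in Section~\ref{sec:hard}. Section~\ref{sec:open} lists open problems, and the Appendix proves two technical lemmas.

\subsection{Algorithm}\label{sec:alg}

If $G\in\KK^{d\times r}$ has rank $d$ and thin singular value decomposition $U\Sigma V^*$, write $f(G)=Uf(\Sigma)V^*$. When $|f|=1$, the rows of $f(G)$ are orthonormal.

\begin{algorithm}\label{alg}
Solve (\ref{eq:sdp}) to obtain $X_i,Y_j\in\CC^{d\times m}$. Draw an $m\times r$ matrix $R$ of independent complex Gaussians of variance $1/r$, and an independent uniform sign $\epsilon$. With
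\[
L=\sqrt{2(1+d/r)},\qquad f(s)=\min\{s/L,1\},\qquad g(s)=\sqrt{1-f(s)^2},
\]
output
\[
U_i=(f+\ii\epsilon g)(X_iR),\qquad V_j=(g+\ii\epsilon f)(Y_jR).
\]
\end{algorithm}

The Gaussian projection is that of~\cite{BKS}. For $r=d$, the functions $s/2\pm\ii\sqrt{1-s^2/4}$ were used by Wan and Wu~\cite{WW} to prove the upper bound $\pi/2$ for inclusions of factors. Algorithm~\ref{alg} is a finite-dimensional and rectangular form of their argument. Our main contribution is the proof that it cannot be improved.

\subsection{Relation to the conjectures of K\"onig and Haagerup}\label{sec:related}

Let $P_k$ be the projection onto Hermite polynomials of degree $k$ on a Gaussian space, and let $T=\sum_k(-1)^kP_{2k+1}$. Up to conjugation by a Gaussian weight, $T$ is the Fourier sine transform. K\"onig~\cite{Kon} conjectured that in every dimension the real norm $\|T\|_{\infty\to1}$ is attained at the sign of a linear function. This would have made Krivine's bound~\cite{Kri} on $K_G^{\RR}$ sharp. Braverman, Makarychev, Makarychev and Naor~\cite{BMMN} disproved both statements. Over $\CC$, the value of $K_G^{\CC}$ proposed by Haagerup~\cite{Haa87} is $1/\langle Tu,u\rangle$ for $u(z)=z/|z|$, and this remains a conjecture~\cite{HJM}. Theorems~\ref{thm:free} and~\ref{thm:key} show that in free probability, and asymptotically for large matrices, this route to the exact constant succeeds.

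Hermite multipliers have served as gap instances since the work of Davie and Reeds~\cite{Dav,Ree}. The constants $K_{\RR}(1,r)$ were studied in~\cite{BOV}. For the unrestricted complex noncommutative Grothendieck problem the threshold is $1/2$~\cite{NRV,BRS}, and there positive semidefinite instances are already the hardest. Our quartic identity is similar in spirit to the Cotlar identity of Mei and Ricard~\cite{MR}, which concerns a different operator.

\section{Applications}\label{sec:app}

\subsection{Bipartite synchronization}

Suppose that we observe noisy relative transformations $C_{ij}\approx U_iV_j^*$ for the edges $(i,j)$ of a bipartite graph, and set $C_{ij}=0$ on non-edges. Minimizing the sum of $\|C_{ij}-U_iV_j^*\|_F^2$ over the edges has the same solutions as (\ref{eq:problem}) with $r=d$. The matrix $C$ need not be positive semidefinite, so the guarantee of~\cite{BKS} does not apply. For the maximization form and large $d$, we obtain the ratio $2/\pi-o(1)$ over $\UUU_d$, which is optimal, and the ratio $0.568$ over $\OOO_d$.

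\subsection{The bimodule Grothendieck inequality}

An inclusion $\NNN\subset\MMM$ of finite factors is irreducible if $\NNN'\cap\MMM=\CC$. Wan and Wu~\cite{WW} proved that in this case every bounded $\NNN$-bimodule operator $S$ on $L_2(\MMM)$ satisfies
\[
\|S\|_{2\to2}\leq\frac\pi2\,\|S\|_{\infty\to1}.
\]
They showed that the best constant valid for all irreducible inclusions exceeds $K_G^{\CC}$, and conjectured that it is $\pi/2$. We prove this conjecture in Section~\ref{sec:sine}.

\begin{theorem}\label{thm:free}
For the irreducible inclusion of free group factors $L(\mathbb F_2)\subset L(\mathbb F_3)$, there is a bimodule operator $T$ with $\|T\|_{2\to2}=1$ and $\|T\|_{\infty\to1}=2/\pi$.
\end{theorem}

\section{Analysis of the approximation algorithm}\label{sec:analysis}

In this section we prove the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:real}. Let $G$ be a $d\times r$ matrix of independent $\KK$-valued Gaussians of variance $1/r$, with singular values $s_1,\dots,s_d$. For a bounded real function $f$, set
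\[
\ell(f)=\frac1d\,\EE\sum_ks_kf(s_k),\qquad \delta(f)^2=\frac1d\,\EE\sum_kf(s_k)^2-\ell(f)^2 .
\]
The next lemma is the method of Rietz~\cite{Rie}, in the matrix form of~\cite{BKS}.

\begin{lemma}\label{lem:rietz}
Let $X_i,Y_j$ be optimal for (\ref{eq:sdp}), and let $R$ be an $m\times r$ matrix of independent $\KK$-valued Gaussians of variance $1/r$. For bounded real functions $f$ and $g$,
\[
\EE\,\re\sum_{i,j}\tr\left(C_{ij}^*f(X_iR)\,g(Y_jR)^*\right)\geq\big(\ell(f)\ell(g)-\delta(f)\delta(g)\big)\,\SDP(C).
\]
\end{lemma}

\begin{proof}
Put $f^\circ(G)=f(G)-\ell(f)G$. The law of $G$ is invariant under left rotations, so $\EE f^\circ(G)G^*$ and $\EE f^\circ(G)f^\circ(G)^*$ are scalar matrices. Taking traces shows that they equal $0$ and $\delta(f)^2I$.

For $X,Y\in\SSS(d,m)$, the matrix $XR$ has the law of $G$, and $YR-YX^*XR$ is centered and independent of $XR$. Hence $\EE f^\circ(XR)(YR)^*=0$. The same holds for $g$, so
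\[
\EE\,f(X_iR)g(Y_jR)^*=\ell(f)\ell(g)\,X_iY_j^*+\EE\,f^\circ(X_iR)g^\circ(Y_jR)^* .
\]
If $\delta(f)\delta(g)=0$, the last term vanishes. Otherwise, the rows of $f^\circ(X_iR)/\delta(f)$ are orthonormal in the Hilbert space of random vectors, and so are those of $g^\circ(Y_jR)/\delta(g)$. They form a feasible point of (\ref{eq:sdp}). The last term therefore contributes at most $\delta(f)\delta(g)\SDP(C)$ in absolute value.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Averaging over the sign in Algorithm~\ref{alg} gives
\[
\EE_\epsilon\,U_iV_j^*=f(X_iR)g(Y_jR)^*+g(X_iR)f(Y_jR)^*.
\]
By Lemma~\ref{lem:rietz}, the ratio achieved is at least $2\ell(f)\ell(g)-2\delta(f)\delta(g)$.

By the Marchenko--Pastur theorem, the mean empirical law of the $s_k^2$ tends to the law of $x_+(\theta)$ under the probability measure $\frac2\pi\frac{\sin^2\theta}{x_+(\theta)}d\theta$ on $[0,\pi]$. Our integrands are continuous and grow at most linearly in $s$, and the second moment is $1$, so the averages converge.

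In the limit $L^2=x_++x_-$. On the support we thus have $f=\sqrt{x_+}/L$ and $g=\sqrt{x_-}/L$. Since $f$ is linear there, $\delta(f)\to0$ and $\ell(f)\to1/L$. Using the symmetry $\theta\mapsto\pi-\theta$,
\[
\ell(g)\to\frac2{\pi L}\int_0^\pi\sin^2\theta\,\sqrt{\frac{x_-}{x_+}}\,d\theta
=\frac1{\pi L}\int_0^\pi\sin^2\theta\,\frac{x_++x_-}{\sqrt{x_+x_-}}\,d\theta=\frac L2\,\beta(\lambda).
\]
As $\delta(g)\leq1$, the guaranteed ratio tends to $\beta(\lambda)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:real}]
Take $r=d$ and $f(s)=g(s)=\min\{s/s_0,1\}$, where $s_0=2\sin\varphi$ and $\varphi=\pi/10$. Replace each singular value of $f(X_iR)$ and $f(Y_jR)$ by an independent sign with that mean. This gives orthogonal matrices with the same expected objective value.

The limiting density of the singular values is $\frac1\pi\sqrt{4-s^2}$ on $[0,2]$. With $c_0=(4\varphi-\sin4\varphi)/(2\pi)$, integration gives
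\[
\ell(f)\to\frac{c_0}{s_0}+\frac{8\cos^3\varphi}{3\pi}>0.80888,\qquad
\ell(f)^2+\delta(f)^2\to\frac{c_0}{s_0^2}+1-\frac{2\varphi+\sin2\varphi}\pi<0.74024 .
\]
So $\ell(f)^2-\delta(f)^2>0.5683>1/1.76$ for large $d$, and Lemma~\ref{lem:rietz} applies.
\end{proof}

\section{The norm of the sine transform}\label{sec:sine}

We work in two models at once.

\emph{The matrix model.} Let $X$ be a $d\times N$ matrix of independent standard $\KK$-valued Gaussians. We consider matrix-valued functions of $X$. For square matrices of any size put $\tau(F)=\frac1d\EE\tr F$, and for any shape put $\|F\|_p=\tau((FF^*)^{p/2})^{1/p}$. Let $P_k$ be the entrywise projection onto Hermite polynomials of total degree $k$ in the real coordinates of $X$. The functions called $b,h,F_j$ below have size $d\times r$.

\emph{The free model.} Let $s_1,s_2,s_3$ be free standard semicircular variables. Let $\MMM$ be the von Neumann algebra they generate, with trace $\tau$, and let $\NNN$ be generated by $s_1,s_2$. This is the inclusion $L(\mathbb F_2)\subset L(\mathbb F_3)$, and it is irreducible~\cite{VDN,Popa}. The space $L_2(\MMM)$ has an orthonormal basis of Wick polynomials $W(v)$, indexed by words $v$ in the letters $1,2,3$. If $\bar v$ denotes the reversed word, then (see~\cite{BKSp})
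\begin{equation}\label{eq:freewick}
W(v)^*=W(\bar v),\qquad W(v)W(v')=\sum_{v=v_0z,\ v'=\bar zv_0'}W(v_0v_0').
\end{equation}
Let $P_k$ project onto the words that contain the letter $3$ exactly $k$ times. By (\ref{eq:freewick}), each $P_k$ is an $\NNN$-bimodule map. In this model we read $d/r$ as $1$.

In both models, define the sine and cosine transforms
\[
T=\sum_{k\geq0}(-1)^kP_{2k+1},\qquad \Gamma=\sum_{k\geq0}(-1)^kP_{2k}.
\]
They are self-adjoint contractions on $L_2$ that commute with $F\mapsto F^*$, and $\tau\circ\Gamma=\tau$. We call $F$ \emph{odd} if $P_kF=0$ for all even $k$, and a \emph{contraction} if $\|F\|_\infty\leq1$.

\subsection{A quartic identity}

The quantity that controls the norm of $T$ is
\begin{equation}\label{eq:Q}
Q(b,h)=\tau\Big(b\,(Th)^*\;\Gamma\big[(Tb)\,h^*\big]\Big)+\tau\Big((Th)^*\,b\;\Gamma\big[h^*\,(Tb)\big]\Big).
\end{equation}
Since $\tau(x\,\Gamma y)=\tau(y\,\Gamma x)$, we have $2Q(b,h)=\Phi(b,h,b,h)$, where
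\begin{align*}
\Phi(F_1,F_2,F_3,F_4)={}&\tau\big(F_1(TF_2)^*\,\Gamma[(TF_3)F_4^*]\big)+\tau\big((TF_1)F_2^*\,\Gamma[F_3(TF_4)^*]\big)\\
&+\tau\big((TF_2)^*F_3\,\Gamma[F_4^*(TF_1)]\big)+\tau\big(F_2^*(TF_3)\,\Gamma[(TF_4)^*F_1]\big).
\end{align*}

Suppose that $F_j=P_{n_j}F_j$ with each $n_j$ odd. Wick's formula expands $\tau(F_1F_2^*F_3F_4^*)$ as a sum over diagrams. A diagram pairs up the variables of the four factors, never pairing two from the same factor. For Gaussians see~\cite{Jan}. In the free model the expansion follows from (\ref{eq:freewick}), and only noncrossing pairings of equal letters occur.

Let $e_{jk}$ be the number of lines between factors $j$ and $k$, counting only the letter $3$ in the free model. Put
\[
m_1=e_{13}+e_{14}+e_{23}+e_{24},\qquad m_2=e_{12}+e_{13}+e_{24}+e_{34}.
\]
Both numbers are even. The diagram comes from the component of degree $m_1$ of $F_3F_4^*$, and from the component of degree $m_2$ of $F_4^*F_1$. Write $\sigma_j=(-1)^{(n_j-1)/2}$ and $\mu_k=(-1)^{m_k/2}$. Then $\Phi(F_1,F_2,F_3,F_4)$ is the same sum of diagrams, each multiplied by the weight
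\[
w=\mu_1(\sigma_2\sigma_3+\sigma_1\sigma_4)+\mu_2(\sigma_1\sigma_2+\sigma_3\sigma_4).
\]

\begin{lemma}\label{lem:sign}
We have $w=0$ unless $e_{13}$ and $e_{24}$ are both odd.
\end{lemma}

\begin{proof}
Counting lines gives $m_1+m_2=n_1+n_3+2e_{24}=n_2+n_4+2e_{13}$. Therefore
\[
\mu_1\mu_2=-\sigma_1\sigma_3(-1)^{e_{24}}=-\sigma_2\sigma_4(-1)^{e_{13}}.
\]
Substituting the two expressions in turn,
\[
\mu_1w=(\sigma_2\sigma_3+\sigma_1\sigma_4)\big(1-(-1)^{e_{24}}\big)=(\sigma_2\sigma_3+\sigma_1\sigma_4)\big(1-(-1)^{e_{13}}\big).\qedhere
\]
\end{proof}

\subsection{From the identity to the norm}

For $t>0$, let
\[
\nu_\lambda(t)=\max\left\{(u+tv)^2+\lambda(v+tu)^2:\ u,v\in\RR,\ u^2+v^2=1\right\}.
\]

\begin{lemma}\label{lem:resolvent}
In either model, let $b$ be a contraction and let $t>0$. Put
\[
a=Tb,\qquad h=(aa^*+t^2)^{-1}a,\qquad m(t)=\tau(ah^*).
\]
Then $\nu_{d/r}(t)\,m(t)^2\leq m(t)+t\,|Q(b,h)|$.
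\end{lemma}

\begin{proof}
Note that $\|h\|_\infty\leq1/(2t)$. Write $m=m(t)$ and $k=ah^*=aa^*(aa^*+t^2)^{-1}$. Since $k^2+t^2hh^*=k$,
\[
\|k\|_2^2+t^2\|h\|_2^2=m .
\]
Consider the four elements of $L_2$
\[
K=\Gamma[ah^*],\qquad K'=\Gamma[h^*a],\qquad Z=b\,(Th)^*,\qquad Z'=(Th)^*\,b .
\]
The trace $\tau$ takes the value $m$ on each of them. The first two are self-adjoint with $L_2$ norm at most $\|k\|_2$. The last two have $L_2$ norm at most $\|h\|_2$, because $b$ is a contraction. Also $Q(b,h)=\tau(ZK)+\tau(Z'K')$. So for $u^2+v^2=1$,
\begin{align*}
\|uK+tvZ\|_2^2+\|vK'+tuZ'\|_2^2&\leq\|k\|_2^2+t^2\|h\|_2^2+2tuv\,\re Q(b,h)\\
&\leq m+t\,|Q(b,h)| .
\end{align*}
Now $\tau(I_d)=1$ and $\tau(I_r)=r/d$. By the Cauchy--Schwarz inequality, the left side is at least $m^2(u+tv)^2+\frac dr\,m^2(v+tu)^2$. Maximize over $(u,v)$.
\end{proof}

The function $m$ determines the $L_1$ norm. Indeed $s=\frac2\pi\int_0^\infty\frac{s^2}{s^2+t^2}\,dt$ for $s\geq0$, so
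\begin{equation}\label{eq:L1}
\|a\|_1=\frac2\pi\int_0^\infty m(t)\,dt .
\end{equation}

\begin{lemma}\label{lem:integral}
We have $\frac2\pi\int_0^\infty\nu_\lambda(t)^{-1}dt=\beta(\lambda)$.
\end{lemma}

\begin{proof}
The quadratic form defining $\nu_\lambda(t)$ has trace $A=(1+\lambda)(1+t^2)$ and determinant $B^2/4$, where $B=2\sqrt\lambda\,(1-t^2)$. Hence
\[
\frac1{\nu_\lambda(t)}=\frac2{A+\sqrt{A^2-B^2}}=\frac2\pi\int_0^\pi\frac{\sin^2\theta\,d\theta}{A+B\cos\theta}=\frac2\pi\int_0^\pi\frac{\sin^2\theta\,d\theta}{x_++t^2x_-}.
\]
It remains to use $\int_0^\infty(x_++t^2x_-)^{-1}dt=\pi/(2\sqrt{x_+x_-})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Take $T$ in the free model. It is a bimodule map with $\|T\|_{2\to2}=1$.

A noncrossing diagram has $e_{13}e_{24}=0$. By Lemma~\ref{lem:sign}, $Q(b,h)=0$ for all odd polynomials $b$ and $h$. The odd part of $x\in\MMM$ is $(x-\alpha(x))/2$, where $\alpha$ is the automorphism sending $s_3$ to $-s_3$, so taking odd parts does not increase $\|x\|_\infty$. By Kaplansky's density theorem, any odd $b,h\in\MMM$ are thus strong-$*$ limits of uniformly bounded odd polynomials. Each of the four products in (\ref{eq:Q}) has one uniformly bounded factor converging strong-$*$ and one factor converging in $L_2$. The products therefore converge in $L_2$, and $Q(b,h)=0$ for all odd $b,h\in\MMM$.

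Let $b$ be a contraction. Replacing it by its odd part does not change $Tb$. The element $h$ of Lemma~\ref{lem:resolvent} is bounded and odd, so
\[
m(t)\leq\frac1{\nu_1(t)}=\frac1{(1+t)^2}.
\]
By (\ref{eq:L1}), $\|Tb\|_1\leq2/\pi$.

To see equality, recall that the Wick polynomial of degree $k$ in $s_3=2\cos\theta$ is $\sin((k+1)\theta)/\sin\theta$. It follows that $(Tf)(2\cos\theta)=\cot\theta\,f(2\sin\theta)$ for odd functions $f$ of $s_3$ and $0<\theta<\pi/2$. Thus
\[
\|T\operatorname{sign}(s_3)\|_1=\frac4\pi\int_0^{\pi/2}\cot\theta\,\sin^2\theta\,d\theta=\frac2\pi .\qedhere
\]
\end{proof}

The proof works for any number of semicircular variables and any nonempty set of counted letters. When all letters are counted, it says that the sign of a linear function is extremal for $\|T\|_{\infty\to1}$. This is the free form of K\"onig's conjecture.

\section{Integrality Gap}\label{sec:gap}

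From now on we work in the matrix model. A function $F:\KK^{d\times N}\to\KK^{d\times r}$ is \emph{equivariant} if $F(UX)=UF(X)$ for all $U\in\SSS(d,d)$. Taking $U=-I$ shows that such a function is odd. Let $M_z=\sum_kz^kP_k$. For real $z\in[-1,1]$, Mehler's formula $M_zF(X)=\EE_{X'}F(zX+\sqrt{1-z^2}X')$ shows that $M_z$ preserves contractions. The operators $P_k$, $M_z$ and $T$ preserve equivariance.

\begin{theorem}\label{thm:key}
Fix $\rho\in(0,1)$. Let $\gamma_d$ be the supremum of $\|TM_\rho B\|_1$ over all $N$ and all equivariant contractions $B:\KK^{d\times N}\to\KK^{d\times r}$. Then $\limsup\gamma_d\leq\beta(\lambda)$.
\end{theorem}

This does not follow from the usual asymptotic freeness, because $N$ is unrestricted and $B$ need not be a noncommutative polynomial in blocks of $X$. We use the following two lemmas instead. They are proved in the Appendix.

\begin{lemma}\label{lem:crossing}
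For odd $n_1,\dots,n_4$ there is a constant $c$ such that, for all $r\geq d\geq c$, all $N$ and all equivariant contractions $F_1,\dots,F_4$,
\[
\left|\Phi(P_{n_1}F_1,P_{n_2}F_2,P_{n_3}F_3,P_{n_4}F_4)\right|\leq c\,d^{-1/2}.
\]
\end{lemma}

\begin{lemma}\label{lem:stein}
For $2\leq p<\infty$, let $D_p=\{\tanh\xi:|\im\xi|<\pi/(2p)\}$. If $F$ is a $d\times r$ or $r\times d$ contraction, then $z\mapsto M_zF$ is a holomorphic map from $D_p$ into the closed unit ball of $L_p$.
\end{lemma}

The open set $D_p$ contains $(-1,1)$, and it contains $\ii y$ whenever $|y|<\tan(\pi/2p)$. This lets us remove the restriction on degrees.

\begin{lemma}\label{lem:Qsmall}
Fix $\rho,\eta\in(0,1)$. Then $Q(M_\rho B,M_\eta F)\to0$ as $d\to\infty$, uniformly over $r$, $N$ and equivariant contractions $B,F$.
\end{lemma}

\begin{proof}
Choose $p>2$ with $\max\{\rho,\eta\}<\tan(\pi/2p)$, and define $q$ by $1/p+1/q=1/2$. There is a connected open neighborhood $D$ of $[0,1]$ in $\CC$ on which $\rho z,\eta z\in D_q$ and $\ii\rho z,\ii\eta z\in D_p$. Put $b_z=M_{\rho z}B$ and $g_z=M_{\eta z}(F^*)$, and define
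\[
\Omega(z)=\tau\big(b_z\,(Tg_z)\,\Gamma[(Tb_z)\,g_z]\big)+\tau\big((Tg_z)\,b_z\,\Gamma[g_z\,(Tb_z)]\big).
\]
Then $\Omega(1)=Q(M_\rho B,M_\eta F)$.

On odd functions $TM_z=-\ii M_{\ii z}$. By Lemma~\ref{lem:stein}, $b_z$ and $g_z$ lie in the unit ball of $L_q$, while $Tb_z$ and $Tg_z$ lie in the unit ball of $L_p$. By H\"older's inequality, the four products in $\Omega$ are holomorphic with values in the unit ball of $L_2$. So $\Omega$ is holomorphic on $D$ and $|\Omega|\leq2$.

The Taylor coefficient of order $k$ of $\Omega$ at $0$ is
\[
\frac12\sum_{n_1+\dots+n_4=k}\rho^{n_1+n_3}\eta^{n_2+n_4}\,\Phi(P_{n_1}B,P_{n_2}F,P_{n_3}B,P_{n_4}F).
\]
Take any sequence of data with $d\to\infty$. By Lemma~\ref{lem:crossing}, each coefficient tends to $0$. By Montel's theorem, every subsequence of the functions $\Omega$ has a further subsequence converging locally uniformly on $D$. The limit vanishes to infinite order at $0$, so it is zero. Hence $\Omega(1)\to0$.
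\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Take any sequence of equivariant contractions $B$ with $d\to\infty$. Fix $t>0$, let $b=M_\rho B$, and define $a,h,m(t)$ as in Lemma~\ref{lem:resolvent}. Then $2th$ is an equivariant contraction. We claim that $Q(b,h)\to0$.

The map $a\mapsto(aa^*+t^2)^{-1}a$ is obtained by applying $s\mapsto\re\,(s-\ii t)^{-1}$ to the Hermitian dilation of $a$. By the resolvent identity it is $t^{-2}$-Lipschitz in the Frobenius norm. Let $X_\eta$ be an $\eta$-correlated copy of $X$. Jensen's inequality gives
\begin{align*}
\|h-M_\eta h\|_2^2&\leq\frac1{d\,t^4}\,\EE\|a(X)-a(X_\eta)\|_F^2\\
&=\frac2{t^4}\sum_k(1-\eta^k)\rho^{2k}\|P_kB\|_2^2\leq\frac{2(1-\eta)}{t^4(1-\rho^2)} .
\end{align*}
Also $\|h-M_\eta h\|_\infty\leq1/t$. So for each finite $q$, we have $\|h-M_\eta h\|_q\to0$ as $\eta\to1$, uniformly in $d$.

Choose $p>2$ with $\rho<\tan(\pi/2p)$, and let $1/p+1/q=1/2$. These exponents do not depend on $\eta$. Lemma~\ref{lem:stein} gives $\|a\|_p\leq1$, and H\"older's inequality in (\ref{eq:Q}) yields
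\[
|Q(b,h)-Q(b,M_\eta h)|\leq\frac1t\big(\|h-M_\eta h\|_2+\|h-M_\eta h\|_q\big).
\]
Let $d\to\infty$, using Lemma~\ref{lem:Qsmall}, and then let $\eta\to1$. This proves the claim.

Lemma~\ref{lem:resolvent} now gives $\limsup m(t)\leq1/\nu_\lambda(t)$ for every $t>0$. Since $\|a\|_2\leq1$, we also have $m(t)\leq\min\{1,t^{-2}\}$. The reverse Fatou lemma, (\ref{eq:L1}) and Lemma~\ref{lem:integral} give $\limsup\|a\|_1\leq\beta(\lambda)$.
\end{proof}

To build an instance, let $\Pi B(X)=\int U^*B(UX)\,dU$, with Haar measure on $\SSS(d,d)$, and put
\[
\TTT=TM_\rho\Pi .
\]
This operator is $\KK$-linear, acts on each column separately, and has norm at most $1$ on $L_2$. Since $\Pi$ sends contractions to equivariant contractions,
\begin{equation}\label{eq:sound}
|\tau(A^*\,\TTT B)|\leq\gamma_d\qquad\text{for all contractions }A,B:\KK^{d\times N}\to\KK^{d\times r}.
\end{equation}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:real}]
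Fix $d$ and $\varepsilon>0$. The $d\times N$ function $Z=X/\sqrt N$ satisfies $\TTT Z=\rho Z$ and $\|Z\|_2=1$. Its $L_2$ distance from its polar factor is at most $\|ZZ^*-I\|_2$, which tends to $0$ as $N\to\infty$. So for large $N$ there is a function $Z'$ with finitely many values, all in $\SSS(d,N)$, such that $\|Z-Z'\|_2\leq\varepsilon$.

Let $E_1,\dots,E_n$ be the level sets of $Z'$. Define $d\times d$ matrices $C_{ij}$ by
\[
C_{ij}v=\frac1d\,\EE\left[1_{E_i}\,\TTT(1_{E_j}v)\right],\qquad v\in\KK^d .
\]
For $A=\sum_i1_{E_i}U_i$ and $B=\sum_j1_{E_j}V_j$, with any common number of columns,
\[
\re\tau(A^*\,\TTT B)=\re\sum_{i,j}\tr\left(C_{ij}^*U_iV_j^*\right).
\]
By (\ref{eq:sound}), $\OPT_r(C)\leq\gamma_d$. Taking $A=B=Z'$ gives $\SDP(C)\geq\rho-2\varepsilon$. Thus $K_{\KK}(d,r)\geq\rho/\gamma_d$. Apply Theorem~\ref{thm:key} and let $\rho\to1$.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

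We prove Theorem~\ref{thm:hard} by adapting the reduction of~\cite{RS}. A unique game is a bipartite graph with a permutation $\pi_{uv}$ of $\{1,\dots,k\}$ on each edge $(u,v)$. A labeling $l$ satisfies that edge if $l(v)=\pi_{uv}(l(u))$. The Unique Games Conjecture states that for each $\delta>0$ there is $k$ for which the following two cases are NP-hard to distinguish: some labeling satisfies a $1-\delta$ fraction of the edges, or none satisfies more than a $\delta$ fraction.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Fix $d$, $\rho\in(0,1)$ and $\varepsilon>0$.

\emph{The test.} Let $\Lambda$ be the group of $d\times d$ monomial matrices whose nonzero entries lie in $\{\pm1,\pm\ii\}\cap\KK$. For uniform $y\in\Lambda$, the real coordinates of $\sqrt d\,y$ have the same means and covariances as those of a standard Gaussian matrix. Normalize them and extend them to a real orthonormal basis of $L_2(\Lambda)$ containing $1$.

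Expand $f:\Lambda^k\to\KK^{d\times r}$ in the product basis, and write $f=\sum_Sf_S$ according to the set $S$ of coordinates involved. Put
\[
f^\rho=\sum_S\rho^{|S|}f_S,\qquad \Inf_l(f)=\sum_{S\ni l}\rho^{2|S|}\|f_S\|_2^2 .
\]
If $f$ is a contraction then so is $f^\rho$, each influence is at most $1$, and the influences sum to at most $1/(1-\rho^2)$.

Let $\tilde f$ be obtained from $f^\rho$ by replacing the nonconstant basis functions of each coordinate with independent standard Gaussians. The Gaussians that replace the entries of $\sqrt d\,y_1,\dots,\sqrt d\,y_k$ form a standard Gaussian matrix $X\in\KK^{d\times dk}$. Set
\[
Jf=\EE[\tilde f\mid X],\qquad \DDD(f,g)=\re\tau\big((Jf)^*\,\TTT Jg\big).
\]
Then $|\DDD(f,g)|\leq1$ for contractions. If $f(y)=g(y)=[\,y_l\ \ 0\,]$, then $Jf$ is linear and equivariant, and $\DDD(f,g)=\rho^3$.

We use the invariance principle~\cite{MOO} in its vector-valued Lipschitz form~\cite{IM}. For each Lipschitz $\Psi:\KK^{d\times r}\to\RR$ there is $\kappa>0$, independent of $k$, such that
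\[
|\EE\Psi(f^\rho)-\EE\Psi(\tilde f)|\leq\varepsilon^2
\]
for every contraction $f$ whose influences are all at most $\kappa$. Let $\mathcal B$ be the operator norm unit ball, and apply this to the Lipschitz function
\[
\Psi(Z)=\|Z\|_F^2-\operatorname{dist}_F(Z,\mathcal B)^2=\max_{Y\in\mathcal B}\big(2\re\tr(ZY^*)-\|Y\|_F^2\big).
\]
Since $f^\rho$ and $\tilde f$ have the same second moment, we get $\EE\operatorname{dist}_F(\tilde f,\mathcal B)^2\leq\varepsilon^2$. By convexity, $Jf$ is within $\varepsilon$ of a contraction in $L_2$. So (\ref{eq:sound}) gives $\DDD(f,g)\leq\gamma_d+2\varepsilon$ whenever all influences of the contractions $f$ and $g$ are at most $\kappa$.

\emph{The reduction.} Given a unique game, introduce variables $f_v(y),g_v(y)\in\SSS(d,r)$ for each right vertex $v$ and each $y\in\Lambda^k$. For a left vertex $u$, let $f_u(y)$ be the average of $f_v(y\circ\pi_{uv}^{-1})$ over the neighbors $v$ of $u$. Define $g_u$ in the same way. The objective is $\EE_u\DDD(f_u,g_u)$, where $u$ is the left endpoint of a random edge.

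All operators involved are $\KK$-linear and act column by column, so this is an instance of (\ref{eq:problem}) of polynomial size. The finitely many coefficients of $\DDD$ do not depend on the graph, and can be replaced by rationals with arbitrarily small effect.

If a labeling $l$ satisfies a $1-\delta$ fraction of the edges, set $f_v(y)=g_v(y)=[\,y_{l(v)}\ \ 0\,]$. Two independent random edges at $u$ are both satisfied with probability at least $1-2\delta$, so the objective is at least $\rho^3-4\delta$.

Conversely, suppose that the objective exceeds $\gamma_d+3\varepsilon$. With probability at least $\varepsilon$ over $u$, one of $f_u,g_u$ has a coordinate $l$ of influence greater than $\kappa$. Label $u$ by $l$. Influences are convex, so for at least a $\kappa/2$ fraction of the neighbors $v$, the coordinate $\pi_{uv}(l)$ has influence at least $\kappa/2$ in $f_v$ or $g_v$. Each $v$ has at most $4/(\kappa(1-\rho^2))$ such coordinates. Labeling $v$ by a random one satisfies, in expectation, at least an $\varepsilon\kappa^2(1-\rho^2)/8$ fraction of the edges.

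For $\delta$ below this number, it is therefore NP-hard to distinguish value at least $\rho^3-4\delta$ from value at most $\gamma_d+3\varepsilon$. Take $\rho$ close to $1$ and $\varepsilon$ small, then $d$ large as in Theorem~\ref{thm:key}, and finally $\delta$ small.
\end{proof}

\section{Open Problems and Future Work}\label{sec:open}

The first question is whether $K_{\RR}(d)$ also tends to $\pi/2$. Theorem~\ref{thm:real} supplies the lower bound. What is missing is a real substitute for the scalar $\ii$ in Algorithm~\ref{alg}.

Our argument gives no explicit rate of convergence, and it does not determine $K_{\KK}(d)$ for any fixed $d$. Since $K_G^{\CC}<\pi/2<K_G^{\RR}$, one may ask whether $K_{\CC}(d)\leq\pi/2\leq K_{\RR}(d)$ for all $d$. Lemmas~\ref{lem:sign} and~\ref{lem:resolvent} hold for every $d$, so better control of the crossing diagrams would give information in low dimension.

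Finally, the inclusion in Theorem~\ref{thm:free} has infinite index. We do not know whether the constant $\pi/2$ is approached by irreducible inclusions of finite index.

\appendix

\section{Technical proofs: crossing diagrams}

\begin{proof}[Proof of Lemma~\ref{lem:crossing}]
Implied constants depend only on the degrees, and $\|\cdot\|$ denotes the Euclidean norm of a tensor.

\emph{Step 1: the kernel of an equivariant contraction.} Let $F$ be an equivariant contraction and let $n$ be odd. Write $P_nF$ in Wick monomials:
\[
(P_nF)_{a_0b}=\sum f(a_0,\dots,a_n;\,b;\,i_1,\dots,i_n)\;{:}X_{a_1i_1}\overline{X_{a_2i_2}}X_{a_3i_3}\cdots X_{a_ni_n}{:}\,.
\]
The sum is over the pairs $(a_l,i_l)$ with $1\leq l\leq n$, which we call slots. We call $a_0$ slot $0$. The even-numbered factors are conjugated. Over $\CC$, this is the only bidegree that occurs, because $F(e^{\ii\phi}X)=e^{\ii\phi}F(X)$. We take $f$ symmetric in the slots $1,\dots,n$ over $\RR$, and separately in the odd and the even ones over $\CC$. This determines $f$ uniquely, and $\|f\|^2\leq\EE\|F\|_F^2\leq d$.

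By uniqueness, $f$ is an invariant tensor of $\OOO_d$ or $\UUU_d$ in the indices $a_0,\dots,a_n$. The first fundamental theorem of invariant theory~\cite{GW} says that such tensors lie in the span of
\[
\delta_\pi=d^{-(n+1)/4}\prod_{\{k,l\}\in\pi}1_{a_k=a_l},
\]
where $\pi$ ranges over the perfect matchings of $\{0,\dots,n\}$. These are unit vectors, and $0\leq\langle\delta_\pi,\delta_{\pi'}\rangle\leq1/d$ for $\pi\neq\pi'$. So for large $d$,
\begin{equation}\label{eq:brauer}
f=\sqrt d\,\sum_\pi\delta_\pi\otimes c_\pi,\qquad\|c_\pi\|\leq2,
\end{equation}
where $c_\pi$ is a tensor in the indices $b,i_1,\dots,i_n$.

\emph{Step 2: an operator norm bound.} For $S\subset\{1,\dots,n\}$, view $c_\pi$ as a matrix with row index $(i_l)_{l\in S}$ and column index $(b,(i_l)_{l\notin S})$. Let $\|c_\pi\|_S$ be its operator norm. We claim that
\begin{equation}\label{eq:flat}
\|c_\pi\|_S=O(d^{-1/2})\quad\text{if $S\cup\{0\}$ is a union of pairs of $\pi$.}
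\end{equation}

Write $X=n^{-1/2}(X^{(1)}+\dots+X^{(n)})$ with independent standard Gaussian matrices $X^{(l)}$. By Wick's formula and the symmetry of $f$,
\[
\EE\Big[F(X)_{a_0b}\,\overline{X^{(1)}_{a_1i_1}}\,X^{(2)}_{a_2i_2}\cdots\overline{X^{(n)}_{a_ni_n}}\Big]=\kappa_n\,f(a_0,\dots,a_n;b;i_1,\dots,i_n),
\]
where $\kappa_n>0$ depends only on $n$ and the field. Let $\phi$ be a unit tensor in $a_0$ and the slots in $S$. Let $\psi$ be a unit tensor in $b$ and the remaining slots. Contracting the left side with $\phi\otimes\psi$ gives $\EE\,u^TF(X)v$, for random vectors $u\in\CC^d$ and $v\in\CC^r$ with $\EE\|u\|^2=\EE\|v\|^2=1$. Since $F$ is a contraction, the contraction of $f$ with $\phi\otimes\psi$ has absolute value at most $1/\kappa_n$.

Under the hypothesis of (\ref{eq:flat}), $\delta_\pi$ factors across these two groups of indices. We may therefore take $\phi\otimes\psi=\delta_\pi\otimes\phi'\otimes\psi'$, for any unit vectors $\phi'$ and $\psi'$ in the row and column indices. By (\ref{eq:brauer}),
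\[
\Big\|\sum_{\pi'}\langle\delta_\pi,\delta_{\pi'}\rangle\,c_{\pi'}\Big\|_S=O(d^{-1/2}).
\]
The terms with $\pi'\neq\pi$ are $O(1/d)$, and (\ref{eq:flat}) follows.

\emph{Step 3: the value of a diagram.} By Lemma~\ref{lem:sign}, it suffices to bound the diagrams in which $e_{13}$ and $e_{24}$ are both odd. Writing $G_j=P_{n_j}F_j$, these are terms in the Wick expansion of
\[
\tau(G_1G_2^*G_3G_4^*)=\frac1d\sum_{a,a',b,b'}\EE\,(G_1)_{ab}\,\overline{(G_2)_{a'b}}\,(G_3)_{a'b'}\,\overline{(G_4)_{ab'}} .
\]
Substitute (\ref{eq:brauer}) for each $G_j$. Fix a diagram and matchings $\pi_1,\dots,\pi_4$, with corresponding tensors $c_1,\dots,c_4$. There are $O(1)$ such choices. Each line identifies the $a$-indices at its two ends, and also the $i$-indices. The term therefore factors as $d\,\Delta\,\Sigma$, where $\Delta$ is a full contraction of the $\delta_{\pi_j}$, and $\Sigma$ is a full contraction of $c_1,\bar c_2,c_3,\bar c_4$. Contracting two tensors along shared indices gives a tensor of norm at most the product of their norms. Thus $|\Sigma|\leq16$.

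To compute $\Delta$, add two lines to the diagram. One joins the slots $0$ of factors $2$ and $3$, and the other joins the slots $0$ of factors $4$ and $1$. They record the indices $a'$ and $a$. Every slot now lies on one line and in one pair of some $\pi_j$, so lines and pairs form disjoint loops. A loop with $k$ lines also has $k$ pairs, and it contributes the factor $d\cdot d^{-k/2}$ to $\Delta$. No line joins a factor to itself, so $k\geq2$. The term equals
\[
d^{\,1-E/2}\,\Sigma,\qquad\text{where }E=\sum_{\text{loops}}(k-2).
\]
If $E\geq3$, this is $O(d^{-1/2})$.

\emph{Step 4: the case $E\leq2$.} Place the factors $1,2,3,4$ in order at the corners of a square. Each loop traces a closed walk along its sides and diagonals. Call a loop long if $k\geq3$. A loop with $k=2$ uses a single side or diagonal twice. Since $e_{13}$ and $e_{24}$ are odd, each diagonal is used by a long loop.

A loop with $k=3$ traces a triangle, which contains exactly one diagonal. Hence $E=2$, and there are two possibilities. Either the only long loop has length four and uses both diagonals, in which case it uses at most two sides. Or there are two triangles, one on each diagonal, in which case they share a side and use three sides in total.

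In both cases some side $\{j,j'\}$ is used by no long loop. All lines between $j$ and $j'$ then lie in loops of length two. So the set $J$ of slots of factor $j$ that are joined to $j'$ is a union of pairs of $\pi_j$.

If the side is $\{2,3\}$ or $\{4,1\}$, then $0\in J$. Put $S=J\setminus\{0\}$. The indices shared by $c_j$ and $c_{j'}$ are then exactly the row indices in $\|c_j\|_S$. If the side is $\{1,2\}$ or $\{3,4\}$, then $0\notin J$. Put $S=\{1,\dots,n_j\}\setminus J$. The shared indices, which now include $b$ or $b'$, are exactly the column indices.

In either case (\ref{eq:flat}) applies, and the contraction of these two tensors has norm at most $\|c_j\|_S\|c_{j'}\|=O(d^{-1/2})$. Contracting with the other two tensors gives $\Sigma=O(d^{-1/2})$. As $E=2$, the term is $O(d^{-1/2})$.
\end{proof}

\section{Technical proofs: complex noise}

\begin{proof}[Proof of Lemma~\ref{lem:stein}]
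On the strip $|\im\xi|\leq\pi/4$ we have $|\tanh\xi|\leq1$. So $M_{\tanh\xi}$ is a family of operators of norm at most $1$ on $L_2$, holomorphic inside the strip and strongly continuous up to its boundary. For real $\xi$, Mehler's formula shows that it also has norm at most $1$ on $L_\infty$.

The matrix-valued spaces $L_p$ form a complex interpolation scale~\cite{PX}. Apply Stein's interpolation theorem~\cite{Ste} on each half of the strip. It shows that $M_{\tanh\xi}$ has norm at most $1$ on $L_s$ when $|\im\xi|=\pi/(2s)$, for $2\leq s\leq\infty$.

For $z=\tanh\xi\in D_p$ we have $s>p$. A $d\times r$ or $r\times d$ matrix has $d$ singular values, so our normalized norms increase with the exponent. Hence
\[
\|M_zF\|_p\leq\|M_zF\|_s\leq\|F\|_s\leq1 .
\]
Finally, a map that is holomorphic into $L_2$ and bounded in $L_p$ is weakly holomorphic into $L_p$, and therefore holomorphic into $L_p$.
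\end{proof}

\end{document}
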